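# Lifting Matrix-Vector Lower Bounds to Communication, with Applications to Trace Estimation

Claude

*Autonomous unpublished manuscript*

## Abstract

Hutch++ and stochastic Krylov methods are known to be optimal in many regimes, but only among algorithms that treat the matrix as a matrix-vector oracle. Machines that store the factors or the rows of a matrix can do much more than multiply by it. We prove that this freedom does not help in the worst case.

Let an $n\times n$ matrix be given as a block of a product of $O(\log n)$ orthogonal matrices, each held by a different player. We show that every randomized protocol with $b\le n^{2-c}$ bits and any number of rounds can be simulated with $\widetilde O(b/n)$ matrix-vector queries. The simulation applies to every problem and every input, has inverse-polynomial backward error, and preserves small failure probabilities. A converse also holds, so communication complexity equals $n$ times query complexity up to logarithmic factors.

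As a consequence, estimating the trace of an implicit positive semidefinite matrix to small relative error $\epsilon$ with failure probability $\delta$ takes $\widetilde\Theta(n\sqrt{\log(1/\delta)}/\epsilon)$ bits. For explicit $N\times N$ Gram matrices with condition number $\kappa$, we obtain $\widetilde\Theta(N\sqrt\kappa)$ bounds for the log-determinant and the trace of the inverse, over polynomial ranges of $\kappa$.

## 1 Introduction

Gaussian process likelihoods, network centrality measures and curvature statistics of neural networks all involve traces of matrices that are too expensive to form. The standard estimators access such a matrix $A$ only through products $Ax$, and their cost in this *matrix-vector model* is well understood.

For positive semidefinite (PSD) $A$, Hutch++ [1] returns a $(1\pm\epsilon)$-approximation to $\mathrm{tr}(A)$ with probability $1-\delta$ from $O(\sqrt{\log(1/\delta)}/\epsilon+\log(1/\delta))$ queries. Jiang, Pham, Woodruff and Zhang [2] achieved the same bound non-adaptively and showed that it is nearly tight. One of their motivations was that such algorithms give low-communication protocols and low-memory streaming algorithms.

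Query lower bounds do not show that those protocols are optimal. A matrix is usually implicit because it is assembled from pieces, such as the layer Jacobians of a network or the row blocks of a data set. A machine that holds one piece can invert it, diagonalize it, or hash it, and this can help. If two machines hold orthogonal matrices $V_1,V_2$, then $\mathrm{tr}(V_2V_1)$ is an inner product. They can estimate it to within $\epsilon n$ using $\widetilde O(1/\epsilon^2)$ bits, far less than the cost of sending one vector.

It is therefore natural to ask whether matrix-vector lower bounds reflect the difficulty of the problems or only a weakness of the oracle. We show that with logarithmically many pieces they reflect the difficulty of the problems.

### 1.1 Our Contributions

**A Lifting Theorem.** Our main result turns an arbitrary protocol into a matrix-vector algorithm.

**Theorem 1.1** (Informal version of Theorems 3.1 and 3.2). *Let an $n\times n$ matrix be given as a block of a product of $O(\log n)$ orthogonal matrices of dimension $O(n)$, one per player. Up to inverse-polynomial backward error, every problem with matrix-vector query complexity $q\le n^{1-c}$ has randomized communication complexity $\widetilde\Theta(nq)$.*

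The theorem needs no symmetry of the problem and no particular hard distribution. Every query lower bound that tolerates inverse-polynomial perturbations can be lifted as a black box.

**Tight Bounds for Trace Estimation.** In particular, Hutch++ and its non-adaptive version are optimal among all protocols.

**Theorem 1.2** (Informal version of Theorem 4.1). *For $\epsilon\ll1/\sqrt{\log(1/\delta)}$, estimating the trace of an implicit PSD matrix to relative error $\epsilon$ with probability $1-\delta$ takes $\widetilde\Theta(n\sqrt{\log(1/\delta)}/\epsilon)$ bits, as long as this is at most $n^{2-c}$.*

The lifting theorem also reaches explicit matrices.

**Theorem 1.3** (Informal version of Theorem 4.2). *Let the rows of $L\in\mathbb R^{N\times N}$ be split among $O(\log N)$ players, and let $M=L^TL$ have condition number at most $\kappa$. For $\kappa$ up to a small power of $N$, estimating $\log\det M$ or $\mathrm{tr}(M^{-1})$ takes $\widetilde\Theta(N\sqrt\kappa)$ bits. For $\mathrm{tr}(M^{-1})$ this also holds when $\widetilde\Omega(N)\le\kappa\le N^{2-c}$.*

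Thus a factor-2 approximation to the single number $\mathrm{tr}(M^{-1})$ can require nearly quadratic communication, even when $\kappa\le N^2$.

**A Mixing Theorem.** The main tool is Theorem 3.4. It shows that sets of rotations of measure as small as $\exp(-d^{2-c})$ multiply to a nearly uniform element of $SO(d)$ after slight smoothing. The only assumption is that no set is strongly informative about the image of any one vector.

### 1.2 Related Work

Table 1 summarizes the results.

| Problem | Queries | Bits, any protocol (**this work**) |
|---|---|---|
| PSD trace, small $\epsilon$ | $\Theta(\sqrt{\log(1/\delta)}/\epsilon)$ | $\widetilde\Theta(n\sqrt{\log(1/\delta)}/\epsilon)$ |
| $\mathrm{tr}(M^{-1})$, $\log\det M$ | $\widetilde\Theta(\sqrt\kappa)$ | $\widetilde\Theta(N\sqrt\kappa)$ |
| Any problem, up to backward error | $q\le n^{1-c}$ | $\widetilde\Theta(nq)$ |

*Table 1: Query and communication complexity, in the parameter ranges of Sections 3 and 4.*

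Query lower bounds for traces appear in [1, 2, 3], and for spectral sums, spectral densities and linear systems in [4, 5, 6, 7]. Some query bounds are derived *from* communication bounds [1, 3, 8]. We prove the reverse implication. The reduction of Chewi et al. [5] is also called lifting, but it compares two kinds of query algorithm.

Known communication lower bounds in linear algebra include quadratic bounds for exact problems [9, 10] and for one-way protocols [11], and bounds that grow logarithmically with the condition number [12]. Our results concern coarse approximation with unlimited interaction.

The outline of our simulation comes from Boolean lifting theorems [13], especially the density-restoring argument of Göös, Pitassi and Watson [14]. Group products were studied as communication problems in [15], and products of orthogonal or unitary matrices in [16, 17]. Ellis, Kindler, Lifshitz and Minzer [18] proved product mixing in compact Lie groups for arbitrary sets of measure at least $\exp(-cd^{1/3})$. We need much smaller sets, for which mixing fails without a further assumption.

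## 2 Problem Setting

**Models.** A *query algorithm* adaptively requests exact products $Ax$ or $A^Tx$. In a *protocol*, players with private inputs and public coins write bits on a shared blackboard. Its cost is the maximum total number of bits. The transcript includes the coins and determines the output. All maps are Borel measurable. A streaming algorithm with $P$ passes and $S$ bits of memory gives a $p$-player protocol of cost $pPS$, so our bounds also apply to $PS$.

**Notation.** We write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. Tildes hide polylogarithmic factors in the dimension, which is always assumed large.

For probability measures on $SO(d)$, $\mu*\nu$ is the law of $UV$ for independent $U\sim\mu$ and $V\sim\nu$. We write $D(\nu)$ for the KL divergence of $\nu$ from Haar measure. For a subspace $S$, $P_S$ is the orthogonal projector, $\mathrm{Stab}(S)\cong SO(S^\perp)$ is the pointwise stabilizer, and $u_S$ is its Haar measure.

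We give $SO(d)$ the Riemannian metric induced by $\|\cdot\|_F$, with Wasserstein distance $\mathcal W_2$. The gradient $\nabla f(V)$ is the skew matrix defined by
$$\langle\nabla f(V),X\rangle=\hat Xf(V):=\tfrac{d}{ds}f(e^{sX}V)\big|_{s=0}\qquad\text{for all skew }X.$$
If $\nu$ has density $f$, its Fisher information is $I(\nu)=\int\|\nabla f\|_F^2/f$. Let $h_t$ be the heat measure generated by $\Delta=\sum_a\hat E_a^2$, where $(E_a)$ is an orthonormal basis of skew matrices. It commutes with every measure under convolution.

We use two standard facts, with sources and derivations in Appendix A.

**Fact 2.1** (Entropy and Transport). *For $d\ge3$:*

1. $D(\nu)=\int_0^\infty I(h_t*\nu)\,dt$, *and* $I(h_t*\nu)\le D(\nu)/t$.
2. $\mathcal W_2(\nu,\mathrm{Haar})^2\le 8D(\nu)/(d-2)$.
3. $D(h_t*\mu)\le D(\nu)+\mathcal W_2(\mu,\nu)^2/(4t)$.

**Fact 2.2** (Heat Noise).

1. *For each subspace $S$ there is a probability measure $\omega$ with $h_t=h_t^S*\omega=\omega*h_t^S$, where $h_t^S$ is the heat measure of $\mathrm{Stab}(S)$.*
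2. *If $\Xi\sim h_t$, then $\|\Xi-I\|\le8\sqrt{td}$ with probability at least $1-e^{-2d}$.*

## 3 The Lifting Theorem

Player $i$ holds $V_i\in SO(m)$. Together the players define the matrix
$$g(V)=\lambda\cdot\big(\text{top-left $n\times n$ block of }V_p\cdots V_1\big).$$

**Theorem 3.1** (Lifting). *Fix $c\in(0,1)$ and $K\ge1$, and let $J=\lceil10K/c\rceil$ and $m=2Jn$. For all large $n$ there are $p=O(\log n)$, $\lambda\in[1,2\sqrt J]$, and distributions $\mathcal D_A$ on $SO(m)^p$, one for each $A\in\mathbb R^{n\times n}$ with $\|A\|\le1/2$, with the following properties.*

1. *If $V\sim\mathcal D_A$, then $\|g(V)-A\|\le n^{-K}$ with probability at least $1-e^{-n}$.*
2. *For every protocol $\Pi$ of cost $1\le b\le n^{2-c}$ there is a query algorithm $\mathrm{Sim}$ making at most $(b/n)\cdot O(\log n)^J$ queries. On every such $A$ it aborts with probability at most $1/100$, and for every set $E$ of transcripts,*
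$$\Pr[\mathrm{Sim}(A)\in E]\le1.01\Pr_{V\sim\mathcal D_A}[\Pi(V)\in E]+e^{-n}.$$

**Theorem 3.2** (Converse). *Let $G$ be an $n\times n$ standard Gaussian matrix and $\sigma=n^{-K-1}$. For every algorithm $\mathcal A$ with $q\le n$ queries there is a protocol $\Pi$ of cost $O(qn\log^2n)$ such that, for every $V$ and every set $E$ of outputs,*
$$\Pr[\Pi(V)\in E]\le\big(2\Pr[\mathcal A(g(V)+\sigma G)\in E]\big)^{1/2}.$$

In either direction, a correct method in one model yields a method in the other whose answer is correct for a matrix within $n^{-K}$ of the input. This is the meaning of Theorem 1.1.

Conditioned on a transcript, the players' factors are independent, and each has lost about $b$ bits of entropy at most. What matters is whether that loss is concentrated on a few directions.

**Definition 3.3** (Spread). A measure $\mu$ on $SO(d)$ is *spread* if, for every unit vector $x$ and $U\sim\mu$, the law of $Ux$ has KL divergence at most $d/100$ from the uniform law on the sphere. A vector violating this bound is *heavy*.

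**Theorem 3.4** (Mixing). *Let $d\ge1000$, $B\ge1$, $\varepsilon\in(0,1)$, $t\ge100\sqrt B/d^2$ and $r\ge4\lceil\log_2(2B/\varepsilon^2)\rceil+2$. If $\mu_1,\dots,\mu_r$ are spread and each $D(\mu_i)\le B$, then $h_{rt}*\mu_r*\cdots*\mu_1$ has density at least $1-\varepsilon$ everywhere.*

The proof shows that each pair of factors halves the divergence. The first factor is spread, so it moves most of the divergence out of any fixed $d/100$ rows. The second factor and the noise then erase nearly everything outside a suitable $d/100$ rows. These steps are the next two lemmas. The first is an entropy inequality of Brascamp–Lieb type in the style of [19, 20], and we prove it by their heat-flow method.

**Lemma 3.5** (Random Rows Carry Little Divergence). *If $S$ is a random subspace with $\mathbb EP_S\preceq\eta I$, then $\mathbb E\,D(u_S*\nu)\le2\eta D(\nu)$.*

**Lemma 3.6** (A Large Set Acts Like a Large Subgroup). *Let $d\ge1000$, and let $\nu$ have a smooth positive density. There is a subspace $H$ of dimension $\lfloor d/100\rfloor$ such that every $\mu$ satisfies*
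$$\mathcal W_2(\mu*\nu,\ \mu*u_H*\nu)^2\le14000\,D(\mu)\,I(\nu)/d^4 .$$

The simulator generates the transcript as if the factors were Haar random. When a direction becomes heavy, it fixes the factors along that direction and makes one query. This recovers $\Omega(n)$ bits of entropy, so it happens $O(b/n)$ times. Theorem 3.4 shows that the transcript is nearly independent of the unqueried part of the matrix.

The noise in Theorem 3.4 limits the accuracy of this construction to about $n^{-c/10}$. To reach $n^{-K}$ we use $J$ groups of players, each encoding the rescaled error left by the earlier groups. The full proof is in Appendix B.

## 4 Lower Bounds

Throughout this section $c\in(0,1)$ is fixed and $K=10$. The constants $c_0$ and $C_0$ are sufficiently small and sufficiently large, respectively. Proofs are in Appendix C.

### 4.1 Implicit PSD Matrices

**Theorem 4.1.** *Let $\delta\le c_0$, $\epsilon\le c_0/\sqrt{\log(1/\delta)}$ and $\sqrt{\log(1/\delta)}/\epsilon\le n^{1-c}$. Suppose $M=g(V)^Tg(V)$ is promised to have trace at least $1$. Estimating $\mathrm{tr}(M)$ to relative error $\epsilon$ with probability $1-\delta$ has communication complexity $\widetilde\Theta(n\sqrt{\log(1/\delta)}/\epsilon)$.*

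We lift a version of the Gaussian lower bound of [2]. The dependence on $\delta$ survives because Theorem 3.1 controls probabilities multiplicatively.

### 4.2 Explicit Gram Matrices

**Theorem 4.2.** *For a suitable $p=O(\log N)$, let $p$ players hold the rows of an $N\times N$ matrix $L$ with $O(\log N)$-bit entries. Suppose the spectrum of $M=L^TL$ is promised to lie in $[1/\kappa,1]$. Each of the following tasks, with success probability $2/3$, has communication complexity $\widetilde\Theta(N\sqrt\kappa)$.*

1. *For $\log^{C_0}N\le\kappa\le N^{c_0}$: estimating $\log\det M$ to within $c_0N/\log N$, or $\mathrm{tr}(M^{-1})$ to within a factor $2$.*
2. *For $N\log^{C_0}N\le\kappa\le N^{2-c}$: estimating $\mathrm{tr}(M^{-1})$ to within a factor $2$.*

We realize $g(V)$ as a Schur complement of a matrix whose block rows belong to the individual players. This costs only logarithmic factors in dimension and condition number.

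## 5 Conclusion

For matrices given as products of logarithmically many factors, matrix-vector complexity determines communication complexity. The optimality of the standard trace estimators therefore extends beyond the oracle model.

Our proof needs $\Theta(\log n)$ players, and we do not know a general lifting theorem for two. It loses logarithmic factors and stops at $n^{2-c}$ bits. We also leave open the values of $\kappa$ between the two ranges of Theorem 4.2, where a query lower bound would now suffice.

## Appendix A: Basic Facts about the Orthogonal Group

Use the basis $(e_ie_j^T-e_je_i^T)/\sqrt2$. Direct computation gives $\sum_aE_a^2=-\frac{d-1}2I$ and $\sum_aE_aXE_a=-X/2$ for skew $X$. Hence
$$\sum_a[E_a,[X,E_a]]=(d-2)X,\tag{1}$$
and $SO(d)$ has Ricci curvature $(d-2)/4$.

**Fact 2.1.** Part 1 is de Bruijn's identity, together with the monotonicity of $I$ along the heat flow. Part 2 is Talagrand's inequality under positive curvature [21].

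For part 3, the heat semigroup $P_t$ satisfies the log-Harnack inequality [21]
$$P_t\log f(x)\le\log P_tf(y)+\mathrm{dist}(x,y)^2/(4t).$$
Let $f$ be the density of $h_t*\mu$, and integrate over an optimal coupling of $\mu$ and $\nu$. The left side becomes $D(h_t*\mu)$. On the right, $\int\log P_tf\,d\nu\le D(\nu)$ because $P_tf$ is a probability density.

**Fact 2.2.** Split the basis into a basis of the Lie algebra of $\mathrm{Stab}(S)$ and one of its complement, so that $\Delta=\Delta_S+\Delta'$. The Casimir operator $\Delta$ commutes with $\Delta_S$, so $\Delta_S$ and $\Delta'$ commute. Each generates a convolution semigroup of probability measures. This proves part 1.

For part 2, fix a unit vector $x$ and put $\psi(\Xi)=\frac12\|\Xi x-x\|^2=1-\langle\Xi x,x\rangle$. Then $\Delta\psi\le d/2$ and $\|\nabla\psi\|_F^2\le\psi$. So $v(s)=\int e^{\psi/(t+s)}dh_s$ satisfies $v'\le\frac{d}{2(t+s)}v$, which gives $v(t)\le2^{d/2}$. Therefore
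$$\Pr[\|\Xi x-x\|\ge4\sqrt{td}]\le2^{d/2}e^{-4d}.$$
A union bound over a $\frac12$-net of size $5^d$ finishes the proof.

## Appendix B: Proof of the Lifting Theorem

**Roadmap.** Section B.1 proves the mixing theorem. Section B.2 simulates one group of players whose product is a noisy copy of an orthogonal matrix. Section B.3 shows that approximate queries to that matrix suffice. Section B.4 combines $J$ groups, and Section B.5 proves the converse.

### B.1 Mixing

*Proof of Lemma 3.5.* First let $\nu$ have a smooth positive density $f$. The density of $u_S*\nu$ is $f_S(V)=\int f(kV)\,du_S(k)$.

Let $\pi_S(X)=X-P_{S^\perp}XP_{S^\perp}$. This is the projection onto the orthogonal complement of the Lie algebra of $\mathrm{Stab}(S)$, and it commutes with conjugation by $\mathrm{Stab}(S)$. Since $f_S$ is invariant under that group,
$$\nabla f_S(V)=\int k^{-1}\,\pi_S(\nabla f(kV))\,k\;du_S(k).$$
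For skew $X$ we have $\|\pi_S(X)\|_F^2\le2\|P_SX\|_F^2$. Cauchy–Schwarz then gives
$$I(u_S*\nu)\le2\int\|P_S\nabla f\|_F^2/f.$$
Averaging over $S$ gives $\mathbb E\,I(u_S*\nu)\le2\eta I(\nu)$. For general $\nu$, apply this to $h_t*\nu$ and integrate over $t$ using Fact 2.1(1). ∎

*Proof of Lemma 3.6.* Let $f$ be the density of $\nu$. Put $Z=\nabla\log f$ and $\Gamma=\int ZZ^Td\nu$, so that $\mathrm{tr}\,\Gamma=I(\nu)$. Let $H$ be spanned by the top $\ell=\lfloor d/100\rfloor$ eigenvectors of $\Gamma$. If $X$ is skew and vanishes on $H$, then
$$\int\|[X,Z]\|_F^2\,d\nu\le4\,\mathrm{tr}(X\Gamma X^T)\le\frac{4I(\nu)}{\ell+1}\|X\|_F^2.\tag{2}$$

The key point is that the rotation generated by $X$ has the same effect on $\nu$ as a different vector field, whose size is controlled by (2). Put $Y_a=[X,E_a]$. Our vector fields satisfy $[\hat X,\hat Y]=-\widehat{[X,Y]}$, so (1) gives
$$(d-2)\hat X=\sum_a(\hat Y_a\hat E_a-\hat E_a\hat Y_a).$$
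Integrating by parts against Haar measure, every smooth $\varphi$ satisfies
$$(d-2)\int f\,\hat X\varphi=\sum_a\int\big(\hat E_af\,\hat Y_a\varphi-\hat Y_af\,\hat E_a\varphi\big)=2\int\langle[X,Z],\nabla\varphi\rangle\,d\nu.$$

Apply this to $\varphi(e^{sX}\,\cdot)$. Left translations are isometries, so the curve $s\mapsto\delta_{e^{sX}}*\nu$ solves a continuity equation whose smooth velocity field has $L^2$ norm $\frac2{d-2}\|[X,Z]\|_{L^2(\nu)}$. Transport along this field and use (2). For $k,k'\in\mathrm{Stab}(H)$ we get
$$\mathcal W_2(\delta_k*\nu,\delta_{k'}*\nu)^2\le\frac{16\,I(\nu)}{(d-2)^2(\ell+1)}\,\mathrm{dist}(k,k')^2,\tag{3}$$
where the distance is geodesic distance in $\mathrm{Stab}(H)$.

Write $U\sim\mu$ as $U_0k$, where $U_0$ is a measurable representative of the coset $U\,\mathrm{Stab}(H)$. By the chain rule, the law of $k$ given $U_0$ has average divergence at most $D(\mu)$ from $u_H$. Fact 2.1(2) on $SO(d-\ell)$ couples $k$ with some $k'\sim u_H$, independent of $U_0$, so that
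$$\mathbb E\,\mathrm{dist}(k,k')^2\le\frac{8D(\mu)}{d-\ell-2}.$$
The law of $U_0k'$ is $\mu*u_H$. By (3) and the convexity of $\mathcal W_2^2$, the quantity in the lemma is at most
$$\frac{128\,D(\mu)I(\nu)}{(d-2)^2(\ell+1)(d-\ell-2)}\le\frac{14000\,D(\mu)I(\nu)}{d^4}.\qquad∎$$

*Proof of Theorem 3.4.* We claim that if $\mu$ is spread and $D(\mu')\le B$, then every $\nu_0$ satisfies
$$D(h_{2t}*\mu'*\mu*\nu_0)\le\tfrac12D(\nu_0).\tag{4}$$
Put $\nu=h_t*\mu*\nu_0$. Convolution does not increase $D$, so $I(\nu)\le D(\nu_0)/t$. Take $H$ from Lemma 3.6. By Fact 2.1(3),
$$D(h_t*\mu'*\nu)\le D(\mu'*u_H*\nu)+\frac{3500B}{t^2d^4}D(\nu_0)\le D(u_H*\mu*\nu_0)+0.35\,D(\nu_0).$$

We have $u_H*\delta_U=\delta_U*u_{U^TH}$. By convexity, the first term on the right is at most $\mathbb E_{U\sim\mu}D(u_{U^TH}*\nu_0)$.

For $z$ uniform on the sphere, Jensen's inequality over the length of a Gaussian vector gives
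$$\mathbb E\,e^{(d/4)\|P_Hz\|^2}\le\mathbb E\,e^{\chi^2_\ell/4}=2^{\ell/2},\qquad \ell=\dim H.$$
By spreadness and the variational formula for KL divergence, every unit vector $x$ satisfies
$$\mathbb E\|P_HUx\|^2\le\frac4d\Big(\frac d{100}+\frac\ell2\ln2\Big)\le0.06.$$
Thus $\mathbb EP_{U^TH}\preceq0.06\,I$. Lemma 3.5 bounds the first term by $0.12\,D(\nu_0)$, which proves (4).

Let $j=\lceil\log_2(2B/\varepsilon^2)\rceil$. By (4), a block of $2j+1$ consecutive factors with heat time $2jt$ has divergence at most $\varepsilon^2/2$. By Pinsker's inequality, its density $f$ satisfies $\int\min(f,1)\ge1-\varepsilon/2$. For two such blocks and any $W$,
$$(f_2*f_1)(W)\ge\int\big(\min(f_2(V),1)+\min(f_1(V^{-1}W),1)-1\big)dV\ge1-\varepsilon.$$
The remaining factors and noise preserve this lower bound. ∎

### B.2 Simulating One Group of Players

Set
$$d=2n,\qquad B_0=d^{2-c/2},\qquad\varepsilon=d^{-2},\qquad r=4\lceil\log_2(2B_0/\varepsilon^2)\rceil+2,\qquad T=400\,r\sqrt{B_0}/d^2.$$

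In the *reference experiment*, $U_1,\dots,U_{2r}$ are Haar on $SO(d)$ and $\Xi,\Xi'\sim h_T$, all independent. Let $U=U_{2r}\cdots U_1$ and $W=\Xi'U\Xi$.

Let $\mathcal U_W$ be the law of $(U_i)$ given $W$. To sample it, draw $\Xi,\Xi',U_1,\dots,U_{2r-1}$ as above and solve for $U_{2r}$.

We also let protocols make *product queries*. Such a query reveals $Ux$ or $U^Tx$ exactly, for a publicly known $x$, and costs no bits.

**Proposition B.1.** *Fix $\gamma\in(0,1)$. Consider a deterministic protocol on $U_1,\dots,U_{2r}$ with $b$ bits and $Q$ product queries. Suppose that $B=(b+1)/\gamma\le B_0$ and $q=Q+200B/d\le d/4$.*

*There is a simulator making at most $q$ queries to $W$ such that, for almost every $W$, it aborts with probability at most $\gamma$. Moreover, it gives every set of transcripts at most $1+\gamma$ times its probability under $\mathcal U_W$.*

*Proof.* Write $W=W_RW_L$, with left half $W_L=U_r\cdots U_1\Xi$ and right half $W_R=\Xi'U_{2r}\cdots U_{r+1}$.

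**Records.** A record consists of the transcript so far and the following data.

- For the left half: subspaces $S_0,\dots,S_r$ of equal dimension, the restrictions $U_i:S_{i-1}\to S_i$, and a matrix $O$ such that $\Xi=kO$ for an unrecorded $k\in\mathrm{Stab}(S_0)$.
- For the right half: subspaces $S'_r,\dots,S'_{2r}$, the corresponding restrictions, and a matrix $O'$ such that $\Xi'=O'k'$ for an unrecorded $k'\in\mathrm{Stab}(S'_{2r})$.

Initially all subspaces are zero and $O=O'=I$. The record determines $W_L^{-1}$ on $S_r$ and $W_R$ on $S'_r$. We call these two the *middle subspaces*.

Under the *free law* of a record, each $U_i$ is Haar subject to its recorded restriction, and $k,k'$ have the time-$T$ heat laws of their groups. All are independent.

The transcript confines each $U_i$ to a set $\mathcal R_i$. Let $\alpha$ be the free probability that $U_i\in\mathcal R_i$ for all $i$, and put $\Phi=\ln(1/\alpha)\ge0$. The *posterior law* is the free law conditioned on this event. It is again a product law.

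**Exposure.** To expose a half along a unit vector orthogonal to one of its subspaces, record the images and preimages of that vector at every level of the half, and enlarge the subspaces. Then use Fact 2.2(1) to write $k=k_{\rm new}w$ with independent factors, and replace $O$ by $wO$. The right half is treated symmetrically.

In the reference experiment, the conditional law given the record remains the posterior law after each bit and each exposure. By Bayes' rule,
$$\text{an exposure outcome has posterior density $\alpha_{\rm new}/\alpha$ relative to its free law.}\tag{5}$$

**Clean halves.** Suppose the subspaces of a half have dimension $s\le d/2$. Choose bases of their complements so that the unrecorded part of each factor lies in $SO(d-s)$. Call the half *clean* if all its posterior factors are spread there.

Each factor has divergence at most $\Phi$. So if $\Phi\le B_0$, Theorem 3.4 gives:
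$$\text{the posterior law of a clean half dominates $(1-\varepsilon)$ times Haar measure on its coset.}\tag{6}$$
The set of heavy vectors is open, by lower semicontinuity of KL divergence. We can therefore select one measurably from a countable dense set.

**The simulator.** Each protocol step begins with both halves clean and $S_r=S_r'$.

1. If the step is a bit, draw it from the posterior and make the speaker's half *active*. If it is a query $Ux$, make the left half active and expose it along the component of $x$ orthogonal to $S_0$, if that is nonzero. A query $U^Tx$ is handled in the same way by the right half.
2. While the active half is not clean, expose it along a heavy vector. Call this a *cleaning*. The outcomes in steps 1 and 2 are drawn from the posterior.
3. If the middle subspaces agree, the protocol step ends. Otherwise let $Z$ be an orthonormal basis for the complement of the smaller one in the larger.
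   - If the left half is active, query $W$ on the known vectors $W_L^{-1}Z$ to obtain $Y$. Expose the right half along $Z$, drawing from the posterior conditioned on $W_RZ=Y$.
   - If the right half is active, query $W^T$ on $W_RZ$ to obtain $Y$. Expose the left half along $Z$, conditioned on $W_L^{-1}Z=Y$.

   Make the other half active and return to step 2.

The inactive half is always clean, and its middle subspace is contained in that of the active half. When the protocol step ends, the answer to any product query is in the record.

The simulator aborts as soon as
$$\Psi=\Phi+\frac d{200}\cdot(\text{number of cleanings})$$
exceeds $B$. It therefore makes at most $q$ queries, and all recorded dimensions are at most $q+1\le d/2$.

**Comparison with the true transcript.** Run the simulator on a Haar random $W$. Given the past, each answer $Y$ is a uniform frame orthogonal to the vectors already known on that side. This is exactly the free law of $Y$.

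Now follow the same steps in the reference experiment, reading off the true values. The only difference is that $Y$ has its posterior law. Let $\rho(Y)$ be its density relative to the free law. Since the inactive half is clean, (6) gives $\rho(Y)\ge1-\varepsilon$ almost everywhere.

At the end of a simulated run, $W$ is Haar subject to the answers. In the reference experiment, (6) shows that its conditional law dominates $1-\varepsilon$ times that law.

Step 3 is performed at most $d$ times. So on runs that do not abort, the reference law of (record, $W$) dominates $(1-\varepsilon)^{d+1}\ge1/(1+\gamma)$ times the simulated law. In both experiments $W$ is Haar. The same domination therefore holds conditionally on almost every $W$.

**Probability of aborting.** By Fubini, for almost every fixed $W$ all answers satisfy $\rho(Y)\ge1-\varepsilon$ almost surely. Fix such a $W$, and consider the expected change of $\Phi$ given the past.

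- A bit increases $\Phi$ by its entropy, which is at most $\ln2$.
- By (5), an exposure in step 1 or 2 decreases $\Phi$ by the divergence between the posterior and free laws of its outcome. For a cleaning this is at least $(d-s)/100\ge d/200$, by data processing.
- In step 3, the outcome has density $\alpha_{\rm new}/(\alpha\rho(Y))$ relative to the free law given $Y$. KL divergence is nonnegative, so $\Phi$ increases by at most $-\ln\rho(Y)\le2\varepsilon$.

Hence
$$\Psi+(b-\text{bits sent})+2\varepsilon\,(d-\text{exposures made in step 3})$$
is a nonnegative supermartingale that starts at most at $b+1$. By the maximal inequality, $\Psi$ exceeds $B$ with probability at most $(b+1)/B=\gamma$. ∎

The simulator consults the protocol only along the history that it generates. The protocol may therefore also receive messages from outside players or oracles with fixed inputs. The simulator waits for those messages and does not need to know those inputs.

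### B.3 Approximate Queries Suffice

Let $\mathcal S_W$ be the law on $SO(d)$ with density proportional to $\exp(-d^4\|W'-W\|_F)$.

**Lemma B.2.** *If $W'\sim\mathcal S_W$, then $\|W'-W\|\le1/d$ with probability at least $1-e^{-2d}$.*

*Moreover, any $q\le d/4$ adaptive exact queries to $W'$ can be emulated with $2q$ queries to $W$ on unit vectors, each answered to within $\zeta=d^{-7}$. The emulation changes all transcript probabilities by a factor $1+o(1)$.*

*Proof.* By a volumetric covering bound, a Frobenius ball of radius $1/(2d)$ has Haar measure at least $(1+4d^{3/2})^{-d^2}$. So the failure probability in the first claim is at most $e^{-d^3/2}(1+4d^{3/2})^{d^2}\le e^{-2d}$.

After orthogonalizing the queries, the information so far has the form $W'X=Y$ for orthonormal frames $X,Y$. Let $\rho_W(X,Y)$ be the average of the density of $\mathcal S_W$ over $\{W':W'X=Y\}$. The answer $y$ to a new query $x\perp X$ has density
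$$\rho_W([X,x],[Y,y])\,/\,\rho_W(X,Y)$$
on the unit sphere of $Y^\perp$. By invariance, $\rho_W(X,Y)$ depends on $W$ only through $WX$. Its logarithm is $d^4$-Lipschitz in $W$.

The emulator keeps approximate values of $WX$ and $W^TY$. On a query $x$ it requests $Wx$, and picks any $\hat W\in SO(d)$ that agrees with all approximate answers to within $\zeta$. It then draws $y$ from the density above, with $\hat W$ in place of $W$.

The frames $F=W[X,x]$ and $\hat F=\hat W[X,x]$ satisfy $\|F-\hat F\|_F\le2\zeta\sqrt d$. The matrix
$$\hat FF^T+(I-\hat F\hat F^T)(I-FF^T)$$
is within $4\zeta\sqrt d$ of $I$. It maps $F$ to $\hat F$ and $F^\perp$ into $\hat F^\perp$. Its polar factor is therefore a rotation within $8\zeta\sqrt d$ of $I$ that takes $F$ to $\hat F$.

Replacing $W$ by $\hat W$ thus changes the logarithms of the numerator and the denominator by at most $8\zeta d^{4.5}$ each. Transposed queries are symmetric. The total change over all queries is $O(d^{-3/2})$. ∎

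### B.4 Proof of Theorem 3.1

**The distributions.** For $\|R\|\le1/2$ define
$$W(R)=\begin{pmatrix}\sqrt{I-RR^T}&R\\-R^T&\sqrt{I-R^TR}\end{pmatrix}\in SO(d),$$
and put $W(R)=I$ otherwise. When $\|R\|\le1/2$, truncating the binomial series approximates a query to $W(R)$ to within $d^{-7}$ using $O(\log n)$ queries to $R$.

Let $\theta=n^{-c/10}$ and $R_1=A$. For $j=1,\dots,J$, draw $W_j'\sim\mathcal S_{W(R_j)}$, and give the $j$th group of $2r$ players a sample from $\mathcal U_{W_j'}$. Let $U^{(j)}$ be their product and $C_j$ its top-right $n\times n$ block. Put
$$R_{j+1}=(R_j-C_j)/\theta.$$

By Fact 2.2(2) and Lemma B.2, except with probability $3Je^{-2d}$, every $j$ satisfies
$$\|U^{(j)}-W(R_j)\|\le1/d+16\sqrt{Td}=O(n^{-c/8}\sqrt{\log n})\le\theta/2.$$
In that case $\|R_j\|\le1/2$ for all $j\le J+1$, and
$$\Big\|A-\sum_{j}\theta^{j-1}C_j\Big\|=\theta^J\|R_{J+1}\|\le n^{-K}.$$

The sum equals $\lambda F_1^T\,\mathrm{diag}(U^{(1)},\dots,U^{(J)})\,F_2$, where $F_1,F_2\in\mathbb R^{m\times n}$ are fixed isometries and $\lambda^2=J\sum_j\theta^{2(j-1)}$. The block diagonal matrix is a product of $p=2rJ$ rotations, each containing one player's factor in one block. Extend $F_1,F_2$ to rotations and absorb them into the last and first factors. This defines $\mathcal D_A$ and proves part 1.

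**The simulation.** We remove the groups from last to first. Let $\gamma=1/(500J)$ and $B=(b+1)/\gamma\le B_0$.

We construct protocols $\Pi_J,\dots,\Pi_0$. The protocol $\Pi_j$ involves groups $1,\dots,j$ and uses at most $b$ bits. It makes at most $Q_j$ product queries to each of these groups and at most $Q_j$ queries to $A$. It either aborts or outputs a transcript of $\Pi$. We start with $\Pi_J=\Pi$ and $Q_J=0$.

Fix $A$, the coins, and the inputs of groups $1,\dots,j-1$. Then $R_j$ is fixed, and $\Pi_j$ is a deterministic protocol for group $j$. Let $\Pi_{j-1}$ use public coins to run the simulator of Proposition B.1 for this protocol, with its queries to $W_j'$ emulated by Lemma B.2. The proposition applies because $W_j'$ has a density.

The emulation needs queries to
$$R_j=\theta^{1-j}\Big(A-\sum_{i<j}\theta^{i-1}C_i\Big).$$
Each takes one query to $A$ and one product query to each earlier group. Thus
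$$Q_{j-1}\le Q_j+O(\log n)\,(Q_j+200B/d).$$
Every $Q_j$ is therefore at most $(b/n)\,O(\log n)^J=o(d)$, as Proposition B.1 requires. The last protocol $\Pi_0$ has no players, and it is the query algorithm $\mathrm{Sim}$.

Let $\beta=3Je^{-2d}$, which bounds the probability that $\|R_j\|>1/2$. Averaging over the fixed inputs and coins gives
$$\Pr[\Pi_{j-1}\in E]\le(1+2\gamma)\Pr[\Pi_j\in E]+\beta,$$
$$\Pr[\Pi_{j-1}\text{ aborts}]\le(1+2\gamma)\big(\Pr[\Pi_j\text{ aborts}]+\gamma\big)+\beta.$$
Iterating $J$ times proves part 2. ∎

### B.5 Proof of Theorem 3.2

The players can compute $gx$ or $g^Tx$, for a unit vector $x$, to within $\sigma/(2\sqrt n)$. They pass a rounded vector through the factors, at a cost of $O(pm\log n)$ bits.

Orthogonalize each query against the earlier queries of the same type. Given the past, the unknown part of the answer from $g+\sigma G$ is a Gaussian of covariance $\sigma^2I$ on a known subspace. Its mean is the projection of $gx$ or $g^Tx$ onto that subspace.

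The players draw this Gaussian with public coins, using their approximate mean. The likelihood ratio of the whole emulated transcript has second moment at most $\exp(q/(4n))\le2$. Cauchy–Schwarz gives the claim. ∎

## Appendix C: Lower Bounds

### C.1 Proof of Theorem 4.1

For the upper bound, apply Theorem 3.2 to Hutch++ [1] with error $\epsilon/2$ and failure probability $\delta^2/4$. Except with probability $e^{-n}\le\delta^2/4$, the perturbation $\sigma G$ changes the trace by a relative amount $o(\epsilon)$.

For the lower bound, let $s=\lceil c_1\sqrt{\log(1/\delta)}/\epsilon\rceil$ for a small constant $c_1$. Taking $c_0\ll c_1$ makes $s$ at least a large multiple of $\log(1/\delta)$. Let $G$ be an $s\times s$ standard Gaussian matrix, and let
$$A=\frac{G}{10\sqrt s}\oplus0.$$
Except with probability $\delta/2$, we have $\|A\|\le1/2$ and $s^2/2\le\|G\|_F^2\le2s^2$. In particular, the promise holds.

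Suppose a protocol has cost at most $ns/\log^{J+1}n$. Theorem 3.1 gives an algorithm with fewer than $s/2$ queries that aborts with probability at most $0.02$. With probability at most $2\delta$, it outputs an estimate that misses $\|G\|_F^2$ by more than $\tau=3\epsilon s^2$.

Complete its left and right query spaces to dimension $\lfloor s/2\rfloor$. Given all the answers, the block of $G$ on the two complements is still standard Gaussian. So $\|G\|_F^2$ is a known number plus a $\chi^2_f$ variable, where $f=\lceil s/2\rceil^2$.

By Stirling's formula, each tail of $\chi_f^2$ beyond distance $\tau\le f/4$ from its mean has probability $\Omega(e^{-O(\tau^2/f)})$. For small $c_1$ this is $\Omega(\sqrt\delta)$. Every estimate fails on one of the two tails. Hence $2\delta\ge\Omega(\sqrt\delta)$, which is false for $\delta\le c_0$. ∎

### C.2 Proof of Theorem 4.2

**Upper bounds.** On $[1/\kappa,1]$, the functions $1/x$ and $\log x$ have Chebyshev approximations of degree $O(\sqrt\kappa\log N)$ with inverse-polynomial error. With $O(1)$ probes, Hutchinson's estimator then gives $\mathrm{tr}(M^{-1})$ within a factor $2$, and $\log\det M$ within $O(\sqrt N\log\kappa)$. Rounding errors grow polynomially in the Chebyshev recurrence, so each product with $M$ costs $O(pN\log N)$ bits.

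**From products to rows.** Apply Theorem 3.1 with $c/4$ in place of $c$. Let $F$ be the first $n$ columns of $I_m$. On $\mathbb R^n\times(\mathbb R^m)^p$ define
$$L(x,z_1,\dots,z_p)=\big(\lambda F^Tz_p,\ \ z_1-V_1Fx,\ \ z_2-V_2z_1,\ \dots,\ z_p-V_pz_{p-1}\big).$$
The first block row is public, and each other block row is known to one player. The dimension is $N=n+pm=\Theta(n\log n)$. Other values of $N$ follow by padding with an identity block.

The Schur complement of the $z$ variables is $g=g(V)$. Forward substitution gives
$$L^{-1}=L_0+a\,F_3\,g^{-1}F_4^T,$$
where $\|L_0\|\le p$, the matrices $F_3,F_4$ are isometries, and $a=\sqrt{(1+p)(1+\lambda^2p)}\ge p$. Also $\|L\|\le\lambda+2$. Hence
$$|\det L|=|\det g|,\qquad\Big|\tfrac1a\|L^{-1}\|_F-\|g^{-1}\|_F\Big|\le\sqrt N,\qquad\|L^{-1}\|=O\big(p(1+\|g^{-1}\|)\big).\tag{7}$$

The hard instances below satisfy $\|A^{-1}\|=O(k)$. We take $k$ to be a sufficiently small constant times $\sqrt\kappa/\log N$, so that $L/(\lambda+3)$ meets the promise. Replacing $g$ by $A$, and rounding $L$ to $O(\log N)$ bits, changes the quantities in (7) negligibly.

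Taking medians reduces the failure probability of a protocol to any constant. By Theorem 3.1, it remains to prove an $\Omega(k)$ query lower bound in each case.

#### Case 1: Small $\kappa$

We use moment matching, as in [5, 6, 7]. We rely on the following simulation lemma of [5].

> Let $A$ be a Haar-random conjugate of a fixed $n\times n$ diagonal matrix, and let $q^2<n$. The transcript of any $q$-query algorithm can be sampled, without knowing the diagonal matrix, from the vectors $A^iz_j$ with $0\le i\le q$ and $1\le j\le q$. Here the $z_j$ are independent standard Gaussian vectors.

Shifting by a multiple of $I$ shows that definiteness plays no role in this lemma.

**Two spectra.** Take $k\equiv4\pmod 8$. The range of $\kappa$ ensures that $k^{12}\le n$ and $k\sqrt n\ge\sqrt N$. Let $T_k$ be the Chebyshev polynomial.

For $\phi\in(0,\pi/2]$, the $k$ roots of $T_k(x)-\cos\phi$ are the points $\sin\vartheta$ with $|\vartheta|<\pi/2$ and $k\vartheta\equiv\pm\phi\pmod{2\pi}$. By Newton's identities, the sum of a polynomial of degree less than $k$ over these roots does not depend on $\phi$.

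Let $\pi_\phi$ give each root $x$ the mass
$$\frac14\Big(\frac{T_{k/4}(x)}{(k/4)\,x}\Big)^2.$$
This is a polynomial of degree $k/2-2$. The masses sum to $1$, by Gauss–Chebyshev quadrature of the Fejér kernel. The first $k/2$ moments of $\pi_\phi$ are independent of $\phi$.

All atoms of $\pi_{\pi/2}$ have $|kx|\ge1$. So
$$\int(kx)^{-2}d\pi_{\pi/2}\le1,\qquad\int\ln|kx|\,d\pi_{\pi/2}\ge0.$$
For small $\phi$, the two central atoms of $\pi_\phi$ have $\phi/2\le|kx|\le\phi$ and total mass at least $0.4$. The $j$th atom beyond them has $|kx|=\Theta(j)$ and mass $O(j^{-2})$. So
$$\int(kx)^{-2}d\pi_\phi\ge0.4\,\phi^{-2},\qquad\int\ln|kx|\,d\pi_\phi\le0.4\ln\phi+O(1).$$

Fix a sufficiently small constant $\phi$, and let $x_1,\dots,x_{2k}$ be the atoms of the two measures. For each $\pi\in\{\pi_{\pi/2},\pi_\phi\}$ put
$$n_l=n\big((1-k^{-4})\pi(x_l)+k^{-5}/2\big).$$
Round the $n_l$ up or down to integers with sum $n$. Let $A$ be a Haar-random conjugate of the diagonal matrix that has eigenvalue $x_l/2$ with this multiplicity.

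The two values of $\ln|\det A|$ differ by at least $n$. The value of $\|A^{-1}\|_F$ is $O(k\sqrt n)$ in one case and $\Omega(k\sqrt n/\phi)$ in the other. By (7), either task distinguishes the two cases.

**Indistinguishability.** Let $q\le k/8$. By rotational invariance, the law of the vectors $A^iz_j$ is determined by the law of their Gram matrix. That matrix consists of the blocks $\sum_l(x_l/2)^iG_l$ for $i\le2q$. The $G_l$ are independent $q\times q$ Wishart matrices with $n_l\pm1$ degrees of freedom.

Each $G_l$ is within total variation $O(q^2/\sqrt{n_l})$ of $n_lI+\sqrt{n_l}\,G$, where $G$ is a Gaussian orthogonal ensemble matrix. To see this, expose one column at a time. Given the leading block $\Sigma$, the new off-diagonal entries are $\mathcal N(0,\Sigma)$, and $\mathbb E\|\Sigma/n_l-I\|_F=O(q/\sqrt{n_l})$. The new diagonal entry is an independent $\chi^2$ variable with $n_l-O(q)$ degrees of freedom, plus a known nonnegative term of mean at most $q$. Each column therefore contributes $O(q/\sqrt{n_l})$.

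Replacing all the $G_l$ in this way costs $O(k^{5.5}/\sqrt n)=o(1)$. The blocks are then jointly Gaussian, with a law determined by the sums $\sum_ln_lx_l^i$ for $i\le4q\le k/2$. These sums agree in the two cases. So $k/8$ queries distinguish the cases with advantage $o(1)$.

#### Case 2: Large $\kappa$

Here $\sqrt N\le k\le n/2$. Let $W$ be a Haar unitary $k\times k$ matrix, viewed as a real $2k\times2k$ matrix. Put
$$A=\tfrac14(I-W)\oplus\tfrac12I,\qquad\xi=\|A^{-1}\|_F/k.$$

The eigenangles of $W$ form a determinantal process with constant intensity $k/(2\pi)$. The probability of an angle within $v/k$ of zero is at most $v/\pi$. The other angles contribute $O(1/v)$ to $\xi^2$ in expectation. So $\Pr[\xi\le\tau]\ge0.9$ for some constant $\tau$.

Fix a constant $v\le1/20$ with $2/v>4\tau+10$. Except with probability $v^2/\pi$, no angle lies within $v^2/k$ of zero. Then $\|A^{-1}\|=O(k)$, and the promise holds.

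Suppose the simulator uses at most $k/2$ queries. By (7) and amplification, we may assume that its estimate $\hat\xi$ satisfies
$$(\xi-2)/2\le\hat\xi\le2(\xi+2),$$
unless it aborts, the promise fails, or an event of probability at most $v/100$ occurs. Let $E$ be the event that it does not abort and $\hat\xi\le2\tau+4$. Then $\Pr[E]\ge1/2$.

The answers determine $W$ on a complex subspace of dimension at most $k/2$. Let $P$ project onto its complement. Given the transcript, the law of $W$ is invariant under $W\mapsto We^{isP}$.

We now use spectral averaging. As $s$ runs over $[0,2\pi]$, the eigenangles of $We^{isP}$ increase with speed at most $1$. Together they wind $\mathrm{rank}\,P\ge k/2$ times around the circle. So the total time they spend in an arc is at least $k/2$ times its length.

Let $X$ be the number of angles in $[v/k,2v/k]$. It follows that
$$\mathbb E[X\mid\text{transcript}]\ge\frac v{4\pi}.$$
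The determinantal formula gives $\mathbb E[X(X-1)]\le(v/2\pi)^2$. Since $\mathbf 1_{X\ge1}\ge X-X(X-1)$,
$$\Pr[E,\ X\ge1,\ \text{the promise holds}]\ge\frac v{8\pi}-\frac{v^2}{4\pi^2}-\frac{v^2}\pi>\frac v{100}.$$
On this event $\xi\ge2/v>4\tau+10$, so $\hat\xi<(\xi-2)/2$. This contradicts the assumed failure probability. ∎
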